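# Stretch-2 all-pairs shortest paths in deterministic Õ(n²) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a 2-approximation of every distance in an undirected unweighted $n$-vertex graph in $n^2\log^{O(1)}n$ time. This running time was previously known only for pairs at distance at least 906, using randomization. For all pairs, the best bound was $n^{2+o(1)}$. The main ingredient extends Coppersmith's $n^2\log^{O(1)}n$ bound for rectangular matrix multiplication from inner dimension $n^{0.172}$ to $n^\alpha$ for every $\alpha<1/2$.

## 1. Introduction

Let $G$ be an undirected unweighted graph with $n$ vertices and distance function $d$. The 2-APSP problem asks for estimates with $d(s,t)\le\hat d(s,t)\le 2d(s,t)$ for all $s,t$. The output has size $n^2$, and any constant stretch below 2 is as hard as Boolean matrix multiplication [DHZ].

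Throughout, $\tilde O$ hides a fixed power of $\log n$, never a factor $n^{o(1)}$.

| Reference | Time | Pairs with stretch 2 |
|---|---|---|
| Dor, Halperin, Zwick [DHZ] | $\tilde O(n^2)$ | $d\ge c\log n$ |
| Gupta [Gup] | $\tilde O(n^2)$, randomized | $d\ge c\log\log n$ |
| Gupta, Shandilya [GS] | $\tilde O(n^2)$, randomized | $d\ge 906$ |
| Roditty [Rod] | $\tilde O(n^{2.25})$ | all |
| Dory et al. [DFK+]; Saha, Ye [SY] | $\tilde O(n^{2.032})$ | all |
| The same, using [Uzn]; see Saggi, Sapir [SS] | $n^{2+o(1)}$ | all |
| **This paper** | $\tilde O(n^2)$, **deterministic** | **all** |

In $\tilde O(n^2)$ time, the best known stretch for all pairs was $7/3$ [SY]. Gupta and Shandilya pose stretch 2 for all pairs in $\tilde O(n^2)$ time as an open problem. We resolve it.

**Theorem 1.** There is a deterministic algorithm that solves 2-APSP for all pairs of vertices of an undirected unweighted graph in $\tilde O(n^2)$ time.

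The proof rests on two new results about matrix products. We use a word RAM with $O(\log n)$-bit words. Matrices are over $\mathbb F_p$ for a prime $n<p\le 2n$, which suffices for Boolean products.

**Theorem 2.** For every fixed $\alpha<1/2$, an $n\times\lceil n^\alpha\rceil$ matrix can be multiplied by an $\lceil n^\alpha\rceil\times n$ matrix deterministically in $\tilde O(n^2)$ time.

**Theorem 3.** Let $\delta=10^{-11}$. An $n\times n$ matrix, given as a list of at most $n^{3/2+\delta}$ nonzero entries, can be multiplied by an $n\times\lceil n^{1/2+\delta}\rceil$ matrix deterministically in $O(n^{2-\delta})$ time.

To my knowledge, the bound in Theorem 2 was known only up to $\alpha=0.172\ldots$ [Cop]. A recent paper removes the logarithms from the bilinear rank in that same range [Opt]. The new bound $\omega(1,\frac12,1)=2$ of [Uzn] gives time $O(n^{2+\varepsilon})$ for each $\varepsilon>0$, but no polylogarithmic bound on the overhead.

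Theorem 2 alone does not suffice, because the $n^{2+o(1)}$ algorithm for 2-APSP needs inner dimension $\sqrt n$. Theorem 3 lets us move strictly below $\sqrt n$.

The constants, including the exponent of the logarithm, are not estimated, and the algorithm is not practical. Whether a combinatorial algorithm achieves Theorem 1 remains open.

### Results used without proof

* **(F1)** [DHZ] Estimates between $d(s,t)$ and $d(s,t)+L$, with $L=O(\log n)$, can be computed for all pairs deterministically in $\tilde O(n^2)$ time.
* **(F2)** [Cop]; see the appendix of [Wil] for an algorithmic exposition. A $b\times k$ by $k\times b$ product with $k\le b^{0.1}$ takes $b^2\log^{O(1)}b$ field operations.
* **(F3)** [Uzn, Corollary 1.2]; see also [ABZ]. Over $\mathbb Q$, $\omega(1,k,1)\le 1+k+\frac1{4k}$ for $k\ge\frac12$. The exponent is symmetric in its three arguments, so $\omega(1,1,\frac12+\rho)\le 2+2\rho^2$ for $\rho\ge0$. A fixed rational bilinear algorithm remains valid modulo every large prime.
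* **(F4)** Given at most $n$ subsets of $[n]$, each of size at least $s$, the greedy algorithm finds a hitting set of size $O((n/s)\log n)$ in $\tilde O(n^2)$ time.

Logarithms are to base 2, and $n$ is assumed to be large.

## 2. Proof of Theorem 1 from Theorems 2 and 3

The split by degree follows [DFK+, SY], and the pivot hierarchy follows Baswana and Kavitha [BK]. Every estimate we produce is at least the true distance. For each unordered pair we keep the smallest estimate found.

First run (F1), and set the distances 0 and 1 directly. It remains to handle pairs with $2\le d(s,t)<L$. Fix a shortest path for each such pair, and put $\Delta=\lceil n^{1/2+\delta/2}\rceil$.

### 2.1 Paths containing a vertex of degree at least Δ

For each $D=\Delta,2\Delta,4\Delta,\ldots\le n$, do the following.

1. Find a set $Z_D$ of size $\tilde O(n/D)$ that contains a neighbour of every vertex of degree at least $D$.
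2. Let $G_D$ consist of the edges that have an endpoint of degree less than $2D$. It has at most $2nD$ edges. Run BFS in $G_D$ from every $z\in Z_D$, in total time $\tilde O(n^2)$.
3. For all $0\le i,j\le L$, use one Boolean product to find the pairs $(s,t)$ for which some $z\in Z_D$ has $d_{G_D}(s,z)\le i$ and $d_{G_D}(z,t)\le j$. Give these pairs the estimate $i+j$.

Since $|Z_D|\le n^{1/2-\delta/4}$, step 3 takes $\tilde O(n^2)$ time by Theorem 2.

Suppose the largest degree on the $s$–$t$ path lies in $[D,2D)$ and is attained at $v$. Let $z\in Z_D$ be a neighbour of $v$. The path and the edge $vz$ both lie in $G_D$. Hence the estimate is at most $d(s,t)+2\le2d(s,t)$.

### 2.2 Paths all of whose degrees are below Δ

Let $H$ be the subgraph induced by the vertices of degree less than $\Delta$. In this subsection, distances and degrees refer to $H$. Let $J=\lfloor\log(n/\Delta)\rfloor$.

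From each vertex $v$, run BFS until the adjacency lists of $2^J$ vertices have been scanned. This takes $O(n)$ time per vertex. Put $e(v,y)=d_H(v,y)$ if $y$ was scanned or is adjacent to a scanned vertex, and $e(v,y)=\infty$ otherwise. Components with fewer than $2^J$ vertices are now solved exactly, and we delete them.

For $0\le j\le J$, let $B_j(v)$ be the first $2^j$ vertices scanned from $v$. Find a set $A_j$ of size $\tilde O(n/2^j)$ that hits every $B_j(v)$, and choose $p_j(v)\in A_j\cap B_j(v)$. For $w\in A_j$ and all $t$, compute values $g_j(w,t)\ge d_H(w,t)$ as follows.

* **Level $j=J$.** Run BFS to depth $2L$ from all of $A_J$ simultaneously, and leave unreached values infinite. Each BFS step is a Boolean product of the adjacency matrix of $H$, with ones on the diagonal, and a matrix with $|A_J|$ columns. We have $n\Delta\le n^{3/2+\delta}$ and $|A_J|=\tilde O(\Delta)\le n^{1/2+\delta}$, so Theorem 3 applies.
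* **Levels $j<J$.** Run Dijkstra's algorithm from $w$ on the edges of $H$ that have an endpoint of degree at most $2^{j+1}$. Also include a shortcut from $w$ to each $y$, of weight
$$\min_{v:\,p_j(v)=w}\big(e(v,w)+e(v,y)\big).$$
All shortcuts of one level are built in $O(n^2)$ time. The searches take $\tilde O(|A_j|\,n2^j)=\tilde O(n^2)$ time.

For every $s,t,j$, output the estimate $e(s,p_j(s))+g_j(p_j(s),t)$. The total time is $\tilde O(n^2)$.

**Correctness.** Suppose the shortest $s$–$t$ path lies in $H$ and has length $d$, with $2\le d<L$. Put $h=\lfloor d/2\rfloor$. Call $j$ *good for $v$* if every vertex of $B_j(v)$ is within distance $h$ of $v$. The index 0 is always good.

Let $j$ be the largest index that is good for $s$ or for $t$. By symmetry, assume it is good for $s$. Then $w=p_j(s)$ satisfies $e(s,w)\le h$. It suffices to show that $g_j(w,t)\le h+d$, since the estimate is then at most $2h+d\le2d$.

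If $j=J$, this follows from the triangle inequality, because $h+d\le 2L$.

If $j<J$, then $j+1$ is good for neither endpoint. By the BFS order, $B_{j+1}(s)$ and $B_{j+1}(t)$ contain the entire balls of radius $h$ around $s$ and $t$. Let $y$ be the path vertex at distance $h+1$ from $s$. Its predecessor was scanned from $s$, so $e(s,y)=h+1$.

The rest of the path has length $d-h-1\le h$. Each of its edges therefore has an endpoint within distance $h-1$ of $t$. All neighbours of that endpoint lie in $B_{j+1}(t)$, so its degree is at most $2^{j+1}$. Thus the search from $w$ can take the shortcut to $y$ and then follow the path, which gives
$$g_j(w,t)\le h+(h+1)+(d-h-1)=h+d.\qquad\blacksquare$$

## 3. Proof of Theorem 3

We use Schönhage's ten-multiplication identity [Sch] and split the products of its tensor power into shared and private ones. The idea of exploiting sparsity in this way is due to Alman and Vassilevska Williams [AV], who treat much thinner matrices.

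Our addition is to apply the identity only at a tiny scale $n^\rho$. It saves $\Omega(\rho)$ in the exponent, while by (F3) the remaining products lose only $O(\rho^2)$.

### 3.1 The identity

Take *outer* variables $x_a,y_b$ for $a,b\in\{1,2,3\}$ and *inner* variables $u_{ab},v_{ab}$ for $a,b\in\{1,2\}$. The $x$ and $u$ variables are the left inputs, and the $y$ and $v$ variables are the right inputs.

Extend $u$ to a $3\times3$ array with zero third column and zero column sums. Extend $v$ to a $3\times 3$ array with zero third row and zero row sums. Put
$$\pi_{ab}=(x_a+u_{ab})(y_b+v_{ab}),\qquad \pi_0=-(x_1+x_2+x_3)(y_1+y_2+y_3).$$
Expanding gives
$$\pi_0+\sum_{a,b\le3}\pi_{ab}=\sum_{a,b\le2}u_{ab}v_{ab}.\tag{1}$$

Take the $10r$-th tensor power. Each word $\tau$ of length $10r$ over the ten indices gives a product $\pi_\tau=\bigotimes_i\pi_{\tau_i}$ of two linear forms. The variables are now also indexed by words. Set to zero every variable that does not have exactly $r$ inner positions. For each $r$-set $I$ of positions, the left variables with inner positions $I$ form a $3^{9r}\times4^r$ matrix $U_I$. The right variables similarly form $V_I$.

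Fix $I$, and fix letters $(a_i,b_i)$ at the positions $i\notin I$. Sum $\pi_\tau$ over all $10^r$ ways to fill the positions in $I$. By (1), both variables of each surviving monomial are inner on $I$, and therefore outer elsewhere. So the sum is the entry of $U_IV_I^{\mathsf T}$ in row $(a_i)_{i\notin I}$ and column $(b_i)_{i\notin I}$.

Let $k=4^r$ and $m=3^{9r}\big\lfloor\binom{10r}{r}^{1/2}\big\rfloor$. Cut two $m\times k$ matrices $U,V$ into blocks of $3^{9r}$ rows, and assign a different set $I$ to each pair of blocks. We obtain explicit linear forms $\alpha_\tau,\beta_\tau$ and sets of words $\Gamma_{ij}$ such that
$$(UV^{\mathsf T})_{ij}=\sum_{\tau\in\Gamma_{ij}}\alpha_\tau(U)\beta_\tau(V).\tag{2}$$
Since $\binom{10r}{r}9^{9r}$ is the largest term in the expansion of $(1+9)^{10r}$,
$$\frac{10^{10r}}{4(10r+1)}\le m^2\le10^{10r}.$$

Call $\tau$ *shared* if it contains fewer than $0.9r$ zeros, and *private* otherwise. Let $\theta=1/3000$. Then $m^\theta\le e^{0.004r}$, and for large $r$ two bounds hold.

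* By the Chernoff bound, there are at most $10^{10r}e^{-r/200}\le m^{2-\theta}$ shared words.
* Each $\Gamma_{ij}$ contains at most $\sum_{l\le r/10}\binom rl9^l\le 2^{0.47r}9^{r/10}\le2^r\le km^{-\theta}$ private words.

### 3.2 The algorithm

Multiply (2) by a new variable $Q_{ij}$, sum over $i,j$, and compare the coefficients of $U_{il}$. If $\alpha_\tau^{il}$ denotes that coefficient in $\alpha_\tau$, then
$$\sum_jQ_{ij}V_{jl}=\sum_\tau\alpha^{il}_\tau\,Q^{(\tau)}\beta_\tau(V),\qquad\text{where } Q^{(\tau)}=\sum_{(i',j'):\,\tau\in\Gamma_{i'j'}}Q_{i'j'}.\tag{3}$$
This identity is bilinear in $Q$ and $V$, so it also holds when the $Q_{ij}$ and $V_{jl}$ are matrix blocks.

Let $\rho=10^{-6}$ and $r=\lfloor(\rho/5)\log_{10}n\rfloor$, so that $m=n^{\rho+o(1)}$. Put $\kappa=\lceil n^{1/2+\delta}\rceil$ and $n'=\lceil n/m\rceil$. After padding, view the sparse input $Q$ as an $m\times m$ array of $n'\times n'$ blocks. View the dense input $V$ as an $m\times k$ array of $n'\times\lceil\kappa/k\rceil$ blocks. Evaluating (3) has three costs.

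* **Linear combinations.** We form all $Q^{(\tau)}$ as lists of entries, all $\beta_\tau(V)$, and the final sums. This takes $\tilde O(m^6n^{3/2+\delta})$ time.
* **Private words.** Multiply directly. Each nonzero entry of $Q$ occurs in at most $km^{-\theta}$ private lists. The time is $O(n^{3/2+\delta}\kappa m^{-\theta})=n^{2+2\delta-\theta\rho+o(1)}$.
* **Shared words.** Use (F3). Since $\kappa\le(n')^{1/2+\rho}$, each product takes $O((n')^{2+3\rho^2})$ time. The total is at most $n^{2-\theta\rho+3\rho^2+o(1)}$.

We have $\theta\rho>30\delta$ and $3\rho^2<\delta$, so all three costs are $O(n^{2-\delta})$. $\blacksquare$

## 4. Proof of Theorem 2

We adapt the method behind $\omega\le9/4$. The separation of a shared leg by quadratic weights, and the two polynomial splittings, come from OpenAI [OAI]. The comparison of slopes of differently oriented polynomial products comes from Uznański [Uzn].

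Those arguments use asymptotic rank, which ignores factors $n^{o(1)}$. We work with a finer relation that permits only polylogarithmic loss per output entry. The main new step is Lemma 6, which carries out the separation within this budget.

### 4.1 Reductions that preserve the cost per output

We identify a bilinear map $T:X\times Y\to Z$ over $\mathbb Q$ with a trilinear form in three groups of variables, called *legs*. One leg is designated as the output. Write $|T|=\dim Z$, and write $T^N$ for the $N$-th tensor power.

Call $T$ *full* if $Z\neq0$ and the values of $T$ span $Z$. Tensor products of full maps are full. We compare only full maps.

Let $\langle a,b,c\rangle$ denote the product of an $a\times b$ matrix and a $b\times c$ matrix. Put $\mathbf 1=\langle1,1,1\rangle$ and $E=\langle1,2,1\rangle$.

A *linear circuit* has gates that each compute a linear combination of two earlier values. Suppose a matrix has at most $s$ rows and at most $s$ columns. Then its $t$-th Kronecker power has a linear circuit of size $O(ts^{t+1})$, obtained by applying one factor at a time (Yates's algorithm).

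**Definition 4.** Write $T\preceq S$ if, for all large $N$, there are positive integers $R,R'$ and a scheme of the following form that computes $R$ independent instances of $T^N$. The scheme applies one linear circuit to the left inputs and one to the right inputs. It then evaluates $R'$ instances of $S^N$ and applies a linear circuit, the *decoder*, to the results. We require:

1. Both $R'|S|^N$ and the size of the decoder are at most $\mathrm{poly}(N)\cdot R|T|^N$.
2. An algorithm writes down the whole scheme in time $2^{O(N)}$. Its constants are rationals whose denominators have no prime factor larger than $\mathrm{poly}(N)$.

The implied constants may depend on $S$ and $T$.

We say that $S$ *degenerates* to $T$ if the following holds after invertible changes of basis on the legs. The variables can be given integer weights so that every monomial of $S$ has nonnegative total weight, and the monomials of weight zero sum to $T$. The three spaces are unchanged, so $|T|=|S|$.

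**Lemma 5.**

* (a) The relation $\preceq$ is reflexive and transitive, and $T\preceq S$ implies $T\otimes F\preceq S\otimes F$.
* (b) If $S$ degenerates to $T$, in particular if they are isomorphic, then $T\preceq S$.
* (c) If $w\le w'$, then $\langle1,w,1\rangle\preceq\langle1,w',1\rangle$ and $\langle1,1,w'\rangle\preceq\langle1,1,w\rangle$.
* (d) If $T$ has tensor rank $|T|$, then $T\preceq\mathbf 1$.
* (e) For every $T$ and all large $j$, we have $T\preceq E^j$ and $\mathbf 1\preceq T\otimes E^j$.

*Proof.* (a) To compose schemes with parameters $(R_1,R_1')$ and $(R_2,R_2')$, use $R_2$ copies of the first and $R_1'$ copies of the second. The polynomial overheads multiply. To tensor with $F$, apply each circuit once for every coordinate of the corresponding leg of $F^N$.

(b) The monomials of $S^N$ have weights between $0$ and $O(N)$. Scale each variable by $\lambda^{\text{weight}}$. The result is a polynomial in $\lambda$ of degree $O(N)$ with constant term $T^N$. Interpolate that term from $\lambda=1,2,\ldots,O(N)$. Use Yates's algorithm for the changes of basis.

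(c) For the first relation, pad with zeros. For the second, split the $(w')^N$ columns into groups of $w^N$. Rounding up at most doubles the number of outputs.

(d) Take the $N$-th power of the rank decomposition and use Yates's algorithm.

(e) Each output of $T$ is an inner product, of length $\dim X$, of linear forms in the two inputs. This gives the first relation.

For the second, fullness lets us write the $o$-th basis vector of $Z$ as $\sum_lT(x_{ol},y_{ol})$. Given scalars $\xi_o,\eta_o$, the vector $\sum_{o,l}T(\xi_ox_{ol},\eta_oy_{ol})$ has coordinates $\xi_o\eta_o$. So $T\otimes E^j$ computes $|T|$ independent scalar products, with the identity as decoder. Now take tensor powers. $\blacksquare$

A *valuation* is a real function $f$ on full maps such that:

* $f(S\otimes T)=f(S)+f(T)$ and $f(E)=1$;
* $T\preceq S$ implies $f(T)\le f(S)$;
* $f$ is unchanged when the two inputs of a map are exchanged.

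Use Lemma 5(c) to compare powers of $w$ with powers of 2. This shows that each valuation has a parameter $\mu\ge0$ with
$$f(\langle1,w,1\rangle)=\log w,\qquad f(\langle1,1,w\rangle)=f(\langle w,1,1\rangle)=-\mu\log w.\tag{4}$$
We will prove that $\mu\ge1/4$. Fix a valuation and put
$$\Phi(T)=|T|\big(f(T)+\mu\log|T|\big).$$
By (4),
$$\Phi(T\otimes\langle1,1,2\rangle)=2\Phi(T),\qquad 2^{f(T\otimes E)}=2\cdot2^{f(T)}.\tag{5}$$

### 4.2 Separating a shared leg

Say that $T=\sum_iT_i$ is a sum of blocks *sharing a leg* if all blocks have that leg in common and use pairwise disjoint variables on each of the other two legs.

**Lemma 6.** Let $T=\sum_iT_i$ be a sum of at least two full blocks sharing a leg.

* (a) If the shared leg is an input, then $\Phi(T)\ge\sum_i\Phi(T_i)$.
* (b) If the shared leg is the output, then $2^{f(T)}\ge\sum_i2^{f(T_i)}$.

*Proof.* Call the shared leg $x$. In case (a), assume by symmetry that it is the left input. Fix positive integers $k_i$, and put
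$$k=\sum_i k_i,\qquad q_i=k_i/k,\qquad\Lambda=\prod_i q_i^{-k_i}=2^{kH(q)},\qquad T'=\bigotimes_i T_i^{k_i},$$
where $H$ denotes entropy. We prove the following for positive integers $w$:
$$\text{in case (a), if } q_i=|T_i|/|T| \text{ for all } i\text{ and } w>\Lambda,\text{ then } T'\otimes\langle1,1,w\rangle\preceq T^k;\tag{6}$$
$$\text{in case (b), if } w<\Lambda,\text{ then } T'\otimes\langle1,w,1\rangle\preceq T^k.\tag{7}$$

The form $T^{kN}$ is a sum of blocks sharing $x$, indexed by words of length $kN$. Let $M$ be the number of words in which each letter $i$ occurs $k_iN$ times. The standard multinomial estimate gives $\Lambda^N/\mathrm{poly}(N)\le M\le\Lambda^N$. Each of these $M$ blocks is $(T')^N$, up to the order of its factors.

*The construction.* Let $B,U,t$ be positive integers bounded by $\mathrm{poly}(N)$. Give some of the $M$ blocks distinct labels $h\in\{0,\ldots,B-1\}^t$. Delete all other blocks by zeroing their unshared variables. This leaves a form $S=\sum_hS_h(x,y_h,z_h)$.

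Consider multiplication of polynomials in $t$ variables:
$$\Pi=\sum_{g\in\{0,\ldots,B-1\}^t}\ \sum_{u\in\{0,\ldots,U-1\}^t}x_gy_uz_{g+u}.$$
Then
$$S\otimes\Pi=\sum_{h,g,u}S_h(x_g,y_{h,u},z_{h,g+u}).$$
Give the variable groups $x_g$, $y_{h,u}$, $z_{h,v}$ the respective weights
$$\|g\|^2,\qquad \|h\|^2+2h\cdot u,\qquad -2h\cdot v.$$
The term $(h,g,u)$ has total weight $\|g-h\|^2$, which lies in $[0,tB^2]$. The part of weight zero is therefore
$$\sum_h\sum_uS_h(x_h,y_{h,u},z_{h,h+u}).\tag{8}$$
Different labels now use disjoint variables on all three legs. Each label contributes an independent instance of $(T')^N\otimes\langle1,1,U^t\rangle$ in case (a), and of $(T')^N\otimes\langle1,U^t,1\rangle$ in case (b).

Evaluation and interpolation in each coordinate write $\Pi$ as a sum of $(B+U-1)^t$ rank-one forms. Whichever leg is the output, the decoder is the $t$-th Kronecker power of a matrix with at most $B+U-1$ rows and columns. We extract (8) by interpolation from $tB^2+1$ scalings, as in Lemma 5(b). Altogether, (8) is computed with
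$$\mathrm{poly}(N)\,(B+U)^t\text{ instances of }T^{kN}\quad\text{and a decoder of size }\mathrm{poly}(N)\,(B+U)^t|T|^{kN}.\tag{9}$$

*The parameters.* Let $B=N^c$ for a large integer constant $c$. Let $t$ be $\log_BM$, rounded up in case (a) and down in case (b). For large $N$ we have $1\le t\le N/2$, so
$$(2t)^t\le N^t\le(BM)^{1/c}\le N\Lambda^{N/c}.$$

In case (a), label all $M$ blocks and take $U=Bt$. Then $(B+U)^t\le3U^t$. If $c$ is large enough, then for all large $N$,
$$U^t\le BN\Lambda^{N+N/c}\le w^N.$$
Repeat the construction $\lceil w^N/U^t\rceil$ times to cover $w^N$ columns. This computes $R=M$ instances of $(T'\otimes\langle1,1,w\rangle)^N$. Since $\Lambda|T'|=|T|^k$, they have at least $w^N|T|^{kN}/\mathrm{poly}(N)$ outputs in total. By (9), condition 1 of Definition 4 holds.

In case (b), label exactly $B^t$ blocks and take $U=\lfloor B/t\rfloor\ge B/(2t)$. Then $(B+U)^t\le3B^t$. If $c$ is large enough, then for all large $N$,
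$$U^t\ge \frac{M}{BN\Lambda^{N/c}}\ge w^N.$$
After padding with zeros, we compute $R=B^t$ instances of $(T'\otimes\langle1,w,1\rangle)^N$. They have $B^t|T|^{kN}$ outputs in total, so (9) again gives condition 1.

In both cases the schemes are explicit and have size $2^{O(N)}$. They divide only by products of integers of size $\mathrm{poly}(N)$. So condition 2 holds as well, which proves (6) and (7).

*Applying the valuation.* Apply $f$ to (6) or (7) and divide by $k$. Multiply all $k_i$ by a growing integer, and take the admissible $w$ closest to $\Lambda$. Then $(\log w)/k\to H(q)$.

In case (a) we get $f(T)\ge\sum_i q_if(T_i)-\mu H(q)$. Here $H(q)=\log|T|-\sum_i q_i\log|T_i|$, and substituting gives the claim.

In case (b) we get $f(T)\ge\sum_i q_if(T_i)+H(q)$ for all positive rational probability vectors $q$. By continuity it holds for all probability vectors. Taking $q_i$ proportional to $2^{f(T_i)}$ gives the claim. $\blacksquare$

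### 4.3 Polynomial products

Let
$$C(m,h)=\sum_{0\le i<m}\ \sum_{0\le j<h}x_iy_jz_{i+j}.$$
The three choices of output leg give three full maps.

* With output $z$, it is the polynomial product $\mathrm{Prod}(m,h)$, which has $m+h-1$ outputs.
* With output $y$, it is the middle product $\mathrm{Mid}(m,h)$, which has $h$ outputs.
* With output $x$, it is $\mathrm{Mid}(h,m)$.

The next lemma is from [OAI], except that we allow unequal block lengths in (b).

**Lemma 7.**

* (a) For $h\ge2$, the sum of two copies of $C(m,h)$ sharing $x$ degenerates to the sum of $C(m,h+1)$ and $C(m,h-1)$ sharing $x$.
* (b) Let $h,h',h''\ge1$ and $\ell=h'+h''+m-1$. Then $C(m,h+\ell)$ degenerates to a sum of three blocks sharing $x$. Two of them are $C(m,h)$ and $C(m,h'')$. The third is isomorphic to $C(m,h')$ with its $y$ and $z$ legs exchanged.

*Proof.* (a) The two copies multiply a pair $(b,c)$ of polynomials, each with $h$ coefficients, by the same polynomial $x(X)$. The map $(b,c)\mapsto b+Xc$ is onto the polynomials with $h+1$ coefficients. Its kernel consists of the pairs $(-Xc,c)$ in which $c$ has $h-1$ coefficients.

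Use the same map on the pair of products. Multiplication by $x(X)$ commutes with these maps. In bases adapted to the two kernels it is therefore block triangular, with diagonal blocks $C(m,h+1)$ and $C(m,h-1)$. Give weight $-1$ to the kernel $y$-variables, weight $+1$ to the kernel $z$-variables, and weight 0 to the rest. The diagonal blocks have weight 0 and the off-diagonal block has weight 1.

(b) Cut the $y$-indices into consecutive intervals of lengths $h,\ h'+m-1,\ h''$. Cut the $z$-indices into consecutive intervals of lengths $h+m-1,\ h',\ h''+m-1$. The first $y$-interval occurs only with the first $z$-interval, and the last only with the last.

Give weight $+1$ to the middle $y$-variables and $-1$ to the middle $z$-variables. All terms have nonnegative weight, and exactly the three matching pairs of intervals have weight zero. The outer blocks are $C(m,h)$ and $C(m,h'')$. The middle block is
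$$\sum_{0\le i<m}\ \sum_{0\le j<h'}x_{m-1-i}\,y_{h+i+j}\,z_{h+m-1+j}.\qquad\blacksquare$$

**Proposition 8.** Every valuation has $\mu\ge1/4$.

*Proof.* Put
$$u(m,h)=\Phi(\mathrm{Prod}(m,h)),\qquad v(m,h)=\Phi(\mathrm{Mid}(m,h)),\qquad \sigma_m=\frac{u(m,m)+v(m,2m-1)}{4m-2}.$$
Note that $u(m,h)=u(h,m)$.

Apply Lemma 7(a) with each of the three output legs, and use Lemma 5(b), Lemma 6 and (5). This shows that each of the sequences
$$h\mapsto u(m,h),\qquad h\mapsto v(m,h),\qquad h\mapsto2^{f(\mathrm{Mid}(h,m))}$$
is concave on $h\ge1$. Any concave sequence $F$ satisfies
$$F(h+1)-F(h)\ge\frac{F(h+\ell)-F(h)}{\ell}.\tag{10}$$

Next apply Lemma 7(b) with output $z$ and $(h',h'')=(2m-1,m)$. Apply it also with output $y$ and $(h',h'')=(m,2m-1)$. In both cases $\ell=4m-2$, and the two additional blocks are $\mathrm{Prod}(m,m)$ and $\mathrm{Mid}(m,2m-1)$. By Lemma 6(a) and (10), for all $h\ge 1$,
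$$u(m,h+1)-u(m,h)\ge\sigma_m,\qquad v(m,h+1)-v(m,h)\ge\sigma_m.\tag{11}$$

Now apply Lemma 7(b) with a shared leg of length $2m$ as the output, and with $h=h'=h''=m$. Here $\ell=4m-1$. For $F(h)=2^{f(\mathrm{Mid}(h,2m))}$, Lemma 6(b) gives $F(m+\ell)\ge3F(m)$. By (10), $F(m+1)\ge\frac{4m+1}{4m-1}F(m)$. Equivalently,
$$v(m+1,2m)-v(m,2m)\ge2m\log\frac{4m+1}{4m-1}.\tag{12}$$

Passing through $u(m,m+1)=u(m+1,m)$ and using (11) twice gives
$$u(m+1,m+1)\ge u(m,m)+\sigma_m+\sigma_{m+1}.$$
Passing through $v(m,2m)$ and $v(m+1,2m)$ and using (11), (12), (11) gives
$$v(m+1,2m+1)\ge v(m,2m-1)+\sigma_m+2m\log\frac{4m+1}{4m-1}+\sigma_{m+1}.$$
Adding these two inequalities, we obtain
$$(4m+2)\sigma_{m+1}\ge4m\,\sigma_m+2\sigma_{m+1}+2m\log\frac{4m+1}{4m-1}.$$
Hence
$$\sigma_{m+1}-\sigma_m\ge\frac12\log\frac{4m+1}{4m-1}\ge\frac14\log\frac{m+1}m,$$
and so $\sigma_m\ge\sigma_1+\frac14\log m$.

For an upper bound, note that $u(m,1)=0$ by (4). Also $\mathrm{Prod}(m,h)$ has rank $m+h-1$, so $f(\mathrm{Prod}(m,h))\le0$ by Lemma 5(d). For any integer $j\ge1$, summing (11) therefore gives
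$$jm\,\sigma_m\le u(m,jm+1)\le\mu\,(j+1)m\log\big((j+1)m\big).$$
Divide by $m\log m$ and let $m\to\infty$. This yields $j/4\le\mu(j+1)$. Now let $j\to\infty$. $\blacksquare$

### 4.4 From valuations to a reduction

The next step is the standard duality between an ordered group and its states [GH].

**Proposition 9.** For every $0<\beta<1/2$ there are powers of two $A\ge2$, $K$ and $J$ such that $A^\beta\le K/J\le A$ and
$$\langle A,K,A\rangle\preceq\langle1,J,1\rangle.$$

*Proof.* Choose positive integers $r,s$ with $\beta<s/r<1/2$, and put $\Theta=\langle2^r,2^s,2^r\rangle$. By (4) and Proposition 8, every valuation satisfies $f(\Theta)=s-2\mu r<0$.

The isomorphism classes of full maps form a commutative monoid under $\otimes$. Let $\mathcal V$ be its group of formal differences, tensored with $\mathbb Q$. Preorder $\mathcal V$ by the cone of nonnegative rational multiples of the elements $[S]-[T]$ with $T\preceq S$. This cone is closed under addition by Lemma 5(a). Define
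$$\varphi(\xi)=\inf\{\lambda\in\mathbb Q:\ \xi\le\lambda[E]\}.$$
The function $\varphi$ is subadditive and positively homogeneous. By Lemma 5(e), it never equals $+\infty$.

Suppose that $\varphi([\Theta])\ge0$. Then $\varphi$ never equals $-\infty$, because $\varphi([\Theta])\le\varphi(\xi)+\varphi([\Theta]-\xi)$. The Hahn–Banach theorem holds, with the same proof, for real-valued functionals on rational vector spaces. It gives a $\mathbb Q$-linear $f\le\varphi$ with $f([\Theta])=\varphi([\Theta])\ge0$.

This $f$ is monotone, since $\xi\le0$ implies $\varphi(\xi)\le0$. Also $f([E])=1$, since $\varphi([E])\le1$ and $\varphi(-[E])\le-1$. Exchanging the two inputs respects $\otimes$ and $\preceq$, and it fixes $E$ and $\Theta$ up to isomorphism. Averaging $f$ over this exchange gives a valuation that is nonnegative on $\Theta$, a contradiction.

Thus $\varphi([\Theta])<0$. Clearing denominators and torsion gives integers $a,b\ge1$ and maps $T\preceq S$ with $a[\Theta]+b[E]+[S]=[T]$ in the group of differences. This means that for some full $F_0$,
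$$\Theta^a\otimes E^b\otimes S\otimes F_0\cong T\otimes F_0.$$
With $F=S\otimes F_0$, we get $\Theta^a\otimes E^b\otimes F\preceq F$. Iterate this relation and apply Lemma 5(e) to $F$. For one fixed $j$ and all large $i$,
$$\Theta^{ai}\preceq\Theta^{ai}\otimes E^{bi}\otimes F\preceq F\preceq E^j.$$
Take $A=2^{rai}$, $K=2^{sai}$ and $J=2^j$, with $i$ large. $\blacksquare$

### 4.5 The algorithm

We may assume $\alpha>0$. Choose $\beta$ with $\alpha<\beta<1/2$, and fix $A,K,J$ from Proposition 9. Put $\eta=(1-\alpha/\beta)/12$.

Let $N=\lfloor\varepsilon\log n\rfloor$, where $\varepsilon>0$ is a small constant. Choose it so that the scheme of Definition 4 is constructed in time at most $n^\eta$, and so that
$$R,\qquad a=A^N,\qquad k=K^N,\qquad j=J^N$$
are all at most $n^\eta$. Since $p>n$ exceeds every prime factor of the denominators, the scheme is valid over $\mathbb F_p$. Let $g=k/j$. This is an integer with $a^\beta\le g\le a$.

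Let $\ell$ be the least integer with $g^\ell\ge n^\alpha$. Then $\ell=O(1)$ and $a^\ell\le n^{\alpha/\beta+\eta}$. Put
$$b=\lceil n/(Ra^\ell)\rceil\ge n^{10\eta}.$$
Call a product of shape $\langle a^ib,\ jg^i,\ a^ib\rangle$ a *level-$i$ product*. After padding, the required product splits into $R^2$ products of level $\ell$, with $O(n^2)$ outputs in total.

For $i\ge 1$, a level-$i$ product is a product of shape $\langle a,k,a\rangle$ on blocks, in which block multiplications have shape $\langle a^{i-1}b,\ g^{i-1},\ a^{i-1}b\rangle$. The scheme is a bilinear identity, so it applies to blocks. An inner product of $j$ pairs of blocks is a level-$(i-1)$ product. The scheme therefore reduces a batch of $R$ level-$i$ products to $R'$ level-$(i-1)$ products.

Let $W=R(a^ib)^2$ be the number of outputs of the batch.

* Encoding takes $O(n^\eta\cdot a^{i-1}b\cdot g^{i-1})=O(W)$ operations, because $g\le a$ and $n^\eta\le b$.
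* Decoding takes $\mathrm{poly}(N)\,Ra^2(a^{i-1}b)^2=\tilde O(W)$ operations.
* The new products have $R'(a^{i-1}b)^2=\tilde O(W)$ outputs in total.

The $Ra^2$ outputs of the scheme are linearly independent forms, so $R'\ge Ra^2\ge R$. Every level thus has at least $R$ products, and rounding up to whole batches costs at most a factor of 2.

There are $O(1)$ levels. Hence all encoding and decoding takes $\tilde O(n^2)$ time, and the level-0 products have $\tilde O(n^2)$ outputs in total. These products have shape $\langle b,j,b\rangle$ with $j\le n^\eta\le b^{0.1}$. By (F2), they take polylogarithmic time per output.

This proves Theorem 2 and completes the proof of Theorem 1. $\blacksquare$
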